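# Log-log vortex collapse for every spin, from one weighted virial inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the Simpson–Zwiers theorem on log-log blowup with a vortex profile for the cubic Schrödinger equation in the plane. The proof needs no self-similar profiles, no radiation profile and no numerics. It also removes the theorem's hypothesis, the Spectral Property, so the result holds for every spin.

## 1. Introduction

Consider
$$iu_t+\Delta u+|u|^2u=0\quad\text{on }\mathbb R^2$$
in the invariant space $H^1_{(m)}$ of $H^1$ functions $e^{im\varphi}f(r)$. Let $Q^{(m)}=e^{im\varphi}Q(r)$, with $Q>0$, be the vortex soliton.

**Theorem.** *Let $m\in\mathbb Z$. There is a nonempty open set $\mathcal P\subset H^1_{(m)}$ such that every solution with data in $\mathcal P$ blows up at a finite time $T$, and*
$$\lim_{t\to T}\|\nabla u(t)\|_{L^2}\sqrt{\frac{T-t}{\log|\log(T-t)|}}=\frac{\|\nabla Q^{(m)}\|_{L^2}}{\sqrt{2\pi}}.$$
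*Moreover, there are continuous functions $\lambda>0$ and $\gamma$ on $[0,T)$, and $u^*\in L^2$, such that*
$$u(t)-\frac{e^{i\gamma(t)}}{\lambda(t)}Q^{(m)}\Big(\frac{\cdot}{\lambda(t)}\Big)\to u^*\quad\text{in }L^2\text{ as }t\to T.$$

### Previous results

Log-log blowup was first constructed by Perelman [P], in dimension one. Merle and Raphaël [MR] developed the $H^1$ theory near the ground state. It assumes the Spectral Property, a coercivity property of a virial form, which was checked numerically in the plane in [FMR].

Simpson and Zwiers [SZ, Theorem 1.1] adapted this theory to prove the theorem above, assuming the Spectral Property for spin $m$. They verified the property numerically for $m=1$ and reported that it fails for $m=2,3$.

I know of no other proof of their theorem. The recent paper [MMSZ] still uses the Merle–Raphaël scheme. (It points to further work on the Spectral Property, which I have not seen.) Kwak and Kwon [KK] prove a log-log bound for all radial blowup solutions without any ansatz, but their bound is one-sided and averaged in time.

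### What is new

The theorem is now unconditional for all $m$. The proof also dispenses with the main constructions that [SZ] import from [MR].

| In [MR, SZ] | Here |
|---|---|
| Nonlinear self-similar profiles with exponentially small error | $Q$ times a quadratic phase |
| A radiation profile and its sharp asymptotics | The integral $\int_0^2\sqrt{4-x^2}\,dx=\pi$ |
| The Spectral Property | An ODE lemma and Plancherel's theorem |
| Local virial, radiative virial and mass-flux estimates | One weighted virial inequality |

Like [SZ], I treat only the equivariant class. The nonradial results of [MR] are not reproved.

The plan is as follows. Let $b$ be the rate of contraction in rescaled time, and freeze a constant $B\approx b$. We use a virial weight that grows like $e^{2Kr}$, starting from a value near $e^{-\pi K^2/B}$. Taking $K>1$ shows that $b$ must decrease at a definite rate. Taking $K<1$ shows that it cannot decrease much faster, and also controls the remainder. Letting $K\to1$ gives the log-log law.

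Several ideas are borrowed. Modulation is from [W, MR], localized virials from [OT], and their combination with mass and energy from [MR, RS]. The weight resembles the Carleman weights of [Bu, D]. The passage from a stationary estimate to a time-integrated one is as in [BZ]. Lemma 1 follows ideas of [CGNT, SW]. Lemma 2 is related to the absence of embedded eigenvalues, proved for $m=0$ in [Ki].

### Notation and quoted facts

By reflection we may take $m\ge0$. We work with radial profiles, whose space is denoted $H$. Integrals without a differential are with respect to $r\,dr$. Put $(f,g)=\operatorname{Re}\int f\bar g$, $\|f\|^2=(f,f)$, and
$$\Delta_0=\partial_r^2+r^{-1}\partial_r,\qquad \Delta=\Delta_0-m^2r^{-2},\qquad \Lambda=1+r\partial_r,$$
$$|\nabla f|^2=|f'|^2+m^2r^{-2}|f|^2,\qquad j(f)=\operatorname{Im}(f'\bar f),\qquad E(f)=\int|\nabla f|^2-\tfrac12|f|^4,$$
$$N_B(f)^2=\int|\nabla f|^2+\langle Br\rangle^{-2}|f|^2,\qquad \|f\|_{\rm loc}=\|e^{-r}f\|.$$
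For $B\le1$, Sobolev's inequality gives $\|e^{-cr}f\|_{L^q}\lesssim N_B(f)$ when $c>0$ and $2\le q<\infty$. For $R\ge0$,
$$\int_{r>R}|f|^4\le4\int_{r>R}|f|^2\int_{r>R}(|f|')^2.\tag{1}$$
Indeed, both $\sup_{r>R}r|f|^2$ and $\int_R^\infty|f|^2dr$ are at most $2\int_{r>R}|f|\,\big||f|'\big|$.

Besides textbook elliptic and Sturm–Liouville theory, we quote three facts.

**(F1)** [C] The equation is locally well posed in $H^1$, and solutions continue while their $H^1$ norm is bounded. Mass and energy are conserved. Regularity and finite variance persist.

**(F2)** [W, Kw, Mi, FG] $Q$ is the unique positive solution in $H$ of $\Delta Q-Q+Q^3=0$. It optimizes the Gagliardo–Nirenberg inequality in $H$, so $E(f)\ge0=E(Q)$ whenever $\|f\|=\|Q\|$. If $m=0$, then $Q$ is strictly decreasing.

**(F3)** (Perron's theorem [H, Ch. X, §11].) Let $Y\ne0$ solve $Y'=(M+o(1))Y$ as $r\to\infty$, with $M$ a constant matrix. Then $r^{-1}\log|Y|$ tends to the real part of an eigenvalue of $M$. The component of $Y$ belonging to eigenvalues with other real parts is $o(|Y|)$.

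In particular, $Q'/Q\to-1$.

## 2. The linearized operators

Let $L_+=-\Delta+1-3Q^2$, $L_-=-\Delta+1-Q^2$ and $d_0=\frac14\|rQ\|^2$. Direct computation gives
$$L_-Q=0,\qquad L_+Q=-2Q^3,\qquad L_+\Lambda Q=-2Q,\qquad L_-(r^2Q)=-4\Lambda Q,$$
as well as $(\Lambda Q,Q)=0$ and $(\Lambda Q,r^2Q)=-4d_0$. Since $Q>0$, we have $L_-\ge0$, with kernel spanned by $Q$. The second variation in (F2) gives
$$(L_+f,f)\ge0\quad\text{for real }f\in H\text{ with }(f,Q)=0.\tag{2}$$

**Lemma 1.** *$L_+$ is invertible. The function $\rho=L_+^{-1}(r^2Q)$ decays exponentially, and $(\rho,Q)=2d_0$. There is $\tau_0>0$ such that*
$$(L_+f_1,f_1)+(L_-f_2,f_2)\ge\tau_0(\|f_1\|^2+\|f_2\|^2)$$
*for all real $f_1,f_2\in H$ satisfying*
$$(f_1,Q)=(f_1,r^2Q)=(f_2,\rho)=0.\tag{3}$$

*Proof.* Suppose $L_+f=0$ with $f\ne0$ real. Then $f\perp Q,Q^3$. By (2), $L_+$ has at most one negative eigenvalue, so by Sturm's theorem $f$ changes sign exactly once. Hence
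$$rQ^2(f/Q)'=-2\int_0^rQ^3f\,t\,dt$$
does not vanish for $r>0$, and $f/Q$ is strictly monotone.

It suffices to find a function $\vartheta$ with exactly one sign change, at $r_*$ say, such that $\vartheta Q\perp f,Q$. For then $(\vartheta Q,f-cQ)=0$ with $c=(f/Q)(r_*)$, although the integrand has one sign.

If $m=0$, take $\vartheta=Q^2-\int Q^4/\int Q^2$. If $m\ge1$, the function $y=r^{1/3}Q$ solves
$$r^{2/3}y''+\tfrac13r^{-1/3}y'-\big(r^{2/3}+(m^2-\tfrac19)r^{-4/3}\big)y+y^3=0.$$
Differentiating gives $L_+y'=\vartheta Q$, where $\vartheta=\frac23r^{-8/3}(2m^2-\frac29-r^2)$. Here $y'\in H$, since it behaves like $r^{m-2/3}$ at $0$. Thus $(\vartheta Q,f)=0$ and $(\vartheta Q,Q)=-2\int_0^\infty y'y^3dr=0$, as required.

The essential spectrum of $L_\pm$ is $[1,\infty)$. So $L_+$ is invertible and $\rho$ decays exponentially. Also $(\rho,Q)=-\frac12(r^2Q,\Lambda Q)=2d_0$.

Equality in (2) forces $L_+f\in\mathbb RQ$, that is, $f\in\mathbb R\Lambda Q$. So the quadratic form is positive on nonzero pairs satisfying (3). Its infimum over such pairs of unit norm is attained if it is below $1$, and is therefore positive. ∎

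Internal modes may exist. We need only that none decays as fast as $Q$.

**Lemma 2.** *Fix $K_0\in(0,1)$ with $K_0^2>1-\tau_0$. If $\tau\in\mathbb R\setminus\{0\}$, $e^{K_0r}f_i\in H$ and*
$$L_+f_1=\tau f_2,\qquad L_-f_2=\tau f_1,$$
*then $f_1=f_2=0$.*

*Proof.* Suppose not. We may take $f_1,f_2$ real and $\tau>0$. Pairing the equations successively with $Q,\Lambda Q,r^2Q,\rho$ gives (3). Lemma 1 then gives $\tau\ge\tau_0$.

The limiting system at infinity has exponents $\pm\sqrt{1-\tau}$ and $\pm\sqrt{1+\tau}$. Only $-\sqrt{1+\tau}$ is compatible with the assumed decay, and its eigenvector has $f_1=-f_2\ne0$. By (F3), $f_i$ and $f_i'$ are $O(e^{-cr}Q)$, and $f_1$ has a fixed sign for large $r$, say positive.

Define
$$\zeta(r)=\frac1{r^2Q^2}\int_r^\infty Qf_1\,t\,dt.$$
Integrating the second equation against $Q$ gives $(f_2/Q)'=\tau r\zeta$. The function $\zeta$ is eventually positive and tends to $0$. It has a last zero $r_1>0$, because $\int r^2Q^2\zeta=\frac12(f_1,r^2Q)=0$.

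Let $\zeta_0=\zeta(r_0)$ be the maximum of $\zeta$ on $[r_1,\infty)$. Set $F=0$ for $r<r_0$, and for $r\ge r_0$ set
$$F=f_1+2\zeta_0\Lambda Q=-\frac{\big(r^2Q^2(\zeta-\zeta_0)\big)'}{rQ}.$$
Since $\zeta'(r_0)=0$, we have $F(r_0)=0$, so $F\in H$. Also $(F,Q)=0$. Integrating by parts,
$$(L_+F,F)=(\tau f_2-4\zeta_0Q,F)=\tau^2\int_{r>r_0}r^2Q^2\,\zeta(\zeta-\zeta_0)<0.$$
This contradicts (2). ∎

## 3. Modulation

Since $(\Lambda Q,r^2Q)\ne0$ and $(Q,\rho)\neq0$, the implicit function theorem gives $\eta_0>0$ with the following property. The functions
$$u=\lambda^{-1}e^{i\gamma}v(\cdot/\lambda),\qquad \|v-Q\|_H<\eta_0,\qquad (v_1-Q,r^2Q)=(v_2,\rho)=0,$$
where $v=v_1+iv_2$, form an open set $\mathcal U\subset H$. On it, $\lambda$, $e^{i\gamma}$ and $v$ are unique and depend continuously on $u$. Along a solution, $\lambda$ and $\gamma$ are $C^1$.

With $ds=\lambda^{-2}dt$, $\omega=\gamma_s$ and $\beta=-\lambda_s/\lambda$, the function $f=v$ solves
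$$if_s+\Delta f-\omega f+i\beta\Lambda f+|f|^2f=S\tag{4}$$
with $S=0$. Define
$$b=(v_2,\Lambda Q)/d_0.$$

Choose $c_0$ so that $((r^2-c_0)Q,\rho)=0$. For a small **constant** $B>0$, put
$$Q_B=e^{-iB(r^2-c_0)/4}Q,\qquad \epsilon=\epsilon_1+i\epsilon_2=v-Q_B,\qquad N=N_B(\epsilon).$$
Then $E(Q_B)=d_0B^2$ and
$$\Delta Q_B-Q_B+iB\Lambda Q_B+Q^2Q_B=\tfrac14B^2r^2Q_B.\tag{5}$$

Let $0<\eta\le\frac14\min(1,\eta_0)$. A *$B$-window* is an interval of $s$ on which $u\in\mathcal U$ and
$$|b-B|\le B^{5/2},\qquad N\le B^{3/2},\qquad \|\epsilon\|\le\eta,\qquad |E(v)|\le B^4.\tag{6}$$

**Lemma 3.** *On a $B$-window,*
$$2(\epsilon,Q_B)=d_0B^2+2d_0B(b-B)+O(B^4+N^2),\tag{7}$$
$$|(\epsilon_1,Q)|+|(\epsilon_1,r^2Q)|+|(\epsilon_2,\rho)|\lesssim B^2,\tag{8}$$
$$|\omega-1|\lesssim B^2,\qquad|\beta-B|\lesssim B^{5/2}.\tag{9}$$

*Proof.* By (5) and (1),
$$E(v)=d_0B^2-2(\epsilon,Q_B)+2B(\epsilon_2,\Lambda Q)+O(B^2N+N^2).$$
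Expanding the phase of $Q_B$ gives $(\epsilon_2,\Lambda Q)=d_0(b-B)+O(B^3)$. This proves (7). Then (8) follows from (7), the orthogonality conditions and the choice of $c_0$.

Next, $N_B(v_1-Q)\lesssim B^{3/2}$ and $N_B(v_2)\lesssim B$. Differentiate the two orthogonality conditions, using (4), $L_-(r^2Q)=-4\Lambda Q$ and $L_+\rho=r^2Q$. This gives
$$4d_0(\beta-b)=O\big(B^{3/2}|\beta|+B|\omega-1|+B^{5/2}\big),$$
$$2d_0(\omega-1)=O\big(B^{3/2}|\omega-1|+B|\beta|+B^2\big),$$
and (9) follows. ∎

Since $E(v)=\lambda^2E(u)$ and $\beta\ge B/2$, on a window starting at $s_1$ we have
$$|E(v(s))|\le e^{-B(s-s_1)}|E(v(s_1))|.\tag{10}$$
By (5) and (9), $f=\epsilon$ solves (4) with
$$S=-2Q^2\epsilon-Q_B^2\bar\epsilon+O\big(Q|\epsilon|^2+B^2\langle r\rangle^2(Q+|Q'|)\big).\tag{11}$$

## 4. The weighted virial inequality

For real functions $g(r)$ and $X(r)$, write $\operatorname{div}g=g'+g/r$ and
$$\mathcal A=-iB\big(g\partial_r+\tfrac12\operatorname{div}g\big)+X,\qquad(\mathcal Af,f)=\int Bg\,j(f)+X|f|^2.$$
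For regular decaying solutions of (4), the usual local mass and momentum identities give
$$\frac d{ds}(\mathcal Af,f)=B\,\mathcal C(f)-2(\mathcal Af,iS),\tag{12}$$
where
$$\begin{aligned}\mathcal C(f)=\int\ &2g'|f'|^2+\Big(\frac{2m^2g}{r^3}-\frac12\Delta_0\operatorname{div}g\Big)|f|^2-\frac12(\operatorname{div}g)|f|^4\\&+\beta(rg'-g)j(f)+\frac{X'}B\big(2j(f)+\beta r|f|^2\big).\end{aligned}$$

### The weights

Write $x=Br$, and use a dot for $d/dx$. Fix $K$ and $\ell$ with $0<2K<\ell<3$. Choose a smooth nonincreasing function $k(x)$, equal to $K$ on some interval $[0,x_1]$ and to $0$ on $[\ell,\infty)$, such that
$$x+4k\dot k>0\quad\text{for }x>0.\tag{13}$$
To construct it, set $k=e^{-1/(\ell-x)}$ just to the left of $\ell$, and interpolate $k^2$ with slope in $(-x/2,0]$. This is possible because $K^2<\ell^2/4$.

Put
$$w(r)=\exp\Big(-\frac2B\int_{Br}^\infty k\,dx\Big),\qquad w_0=w(0)=e^{-\mu/B}.$$
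Then $w_0\le w\le \min(1,w_0e^{2Kr})$. Moreover $w=w_0e^{2Kr}$ for $x\le x_1$, and $w=1$ for $x\ge\ell$. By (13), $K^2\le k^2+x^2/4\le\ell^2/4$ on $[0,\ell]$. Integration gives
$$\pi K^2\le\mu\le\pi\ell^2/4.\tag{14}$$

The *first pair* is
$$g_1=rw,\qquad X_1=\begin{cases}\frac12x^2w,&x\le3,\\ 9-\frac{81}{2}x^{-2},&x\ge3.\end{cases}$$

If $\ell<2$ we also use a *second pair*, whose only purpose is to lower $X(\infty)$. Let $\nu=(4-\ell^2)/8$, $z=(x^2-\ell^2)_+$, and
$$G=z^4(z+\nu)^{-7/2},\qquad g_2=G/B,\qquad X_2=\tfrac12G(x-G).$$
The function $G$ is $C^3$, and $G/x$ is nondecreasing with limit $1$. Put $\kappa_2=(\ell^2+7\nu)/4<1$. At infinity,
$$G=x-2\kappa_2/x+O(x^{-3}),\qquad X_2=\kappa_2+O(x^{-2}),$$
and these expansions may be differentiated. Also
$$G\dot G=x\,\frac{z^7(z+8\nu)}{(z+\nu)^8}\le x,\qquad\text{and hence}\qquad G^2\ge x^2-4\kappa_2.\tag{15}$$
In particular, $\frac12\le G/x\le\dot G\le x/G\le2$ for $x\ge3$.

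A *weight* is a pair
$$(g,X)=\theta(g_1,X_1)+(1-\theta)(g_2,X_2),\qquad0<\theta\le1,$$
where $\theta=1$ if $\ell\ge2$. Let $\kappa=X(\infty)$. If $K>1$, then $\kappa=9$. If $\ell<2$, we can choose $\theta$ so that $\kappa=1$, or so that $\kappa<1$.

Constants may depend on $(k,\theta)$ but never on $B$, and $B$ is taken small depending on $(k,\theta)$.

The definitions give $0\le\operatorname{div}g\le3$ for $x\ge3$, and everywhere
$$0\le\operatorname{div}g\lesssim w\langle r\rangle,\qquad|\mathcal Af|\lesssim Bw\langle r\rangle(|f'|+|f|).\tag{16}$$
Since $w\le e^{-c/B}$ for $x\le x_1/2$, it follows that
$$\|\mathcal AQ_B\|\lesssim e^{-c/B}.\tag{17}$$

Finally, define the dissipation
$$\mathcal D(f)=\int wp\,\big(|\nabla f|^2+\langle x\rangle^{-2}|f|^2\big),\qquad p=\langle r\rangle^{-2}+\min(x,1)^2.$$
We have $p\gtrsim B$ and $wp\gtrsim w_0$. In particular,
$$\mathcal D(f)\gtrsim w_0N_B(f)^2.\tag{18}$$

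**Proposition 4.** *On a $B$-window,*
$$\mathcal C(\epsilon)\ge c\,\mathcal D(\epsilon),\qquad\mathcal C(v)\ge c\,\mathcal D(v)-Cw_0.$$
*If $K>1$, then $\mathcal C(v)\ge c\,\mathcal D(v)$ and $\mathcal D(v)\ge w_0$.*

*Proof.* Let $\mathcal C_i$ be the quadratic part of $\mathcal C$ for the $i$-th pair, with $\beta$ replaced by $B$.

*The first pair.* Put
$$\sigma=\min(1,(3/x)^4),\qquad P=2xk,\qquad h=\sqrt{g_1'}=\sqrt{w(1+P/B)}.$$
Then $X_1'=\frac12\sigma B^2(g_1+rg_1')$. Use the identity $\int h^2|f'|^2=\int|(hf)'|^2+h(\Delta_0h)|f|^2$ and complete the square:
$$\mathcal C_1(f)=\int2\Big|(hf)'+\frac i2\sigma xhf\Big|^2+\Big(\frac{2m^2w}{r^2}+U+\frac{\sigma x^2}2\big(w+(1-\sigma)h^2\big)\Big)|f|^2.$$
Here $U=2h\Delta_0h-\frac12\Delta_0\operatorname{div}g_1=h^2(\log h)''+w'/(2r)$. Explicitly,
$$\frac Uw=(B+P)\dot k+\frac B2\Big(\ddot P-\frac{\dot P^2}{B+P}\Big)+\frac kr.$$
There are three regions.

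- For $x\le x_1$, this equals $K/(r(1+2Kr))$.
- For $x_1\le x\le3$, it equals $2xk\dot k+O(B)$, because $\dot P^2\lesssim P$ there.
- For $x\ge3$, it vanishes.

With (13), we obtain $U+\frac12\sigma x^2w\gtrsim wp\langle x\rangle^{-2}$ everywhere. Since $|h'/h|+\sigma x\lesssim\langle x\rangle^{-1}$ and $wp\le2h^2$, the square then controls $wp|f'|^2$ as well. Thus
$$\mathcal C_1(f)\ge c\,\mathcal D(f)+\int_{x>3}(|f|')^2.$$
For the last term we kept half of the square and used $|f'+iaf|\ge\big||f|'\big|$ for real $a$.

*The second pair.* Completing the square gives
$$\mathcal C_2(f)=\int2\dot G\Big|f'+\frac i2(x-G)f\Big|^2+\Big(\frac G2(x-G\dot G)+\frac{2m^2g_2}{r^3}-\frac12\Delta_0\operatorname{div}g_2\Big)|f|^2.$$
By (15) and the bound $|\Delta_0\operatorname{div}g_2|\lesssim B^2x^{-2}\mathbf 1_{x\ge\ell}$,
$$\mathcal C_2(f)\ge\int_{x>3}(|f|')^2-CB^2\mathcal D(f).$$

*Replacing $B$ by $\beta$.* We have
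$$|rg'-g|\lesssim B^{-2}wp\langle x\rangle^{-1},\qquad r|X'|/B\lesssim B^{-2}wp\langle x\rangle^{-2}.$$
By (9), the replacement costs $O(B^{1/2})\mathcal D(f)$.

*The quartic term.* Let $f$ be $\epsilon$ or $v$. Then $\int_{x>3}|f|^2\le\frac19$. By (1), the quartic term on $x>3$ is absorbed by $\int_{x>3}(|f|')^2$. Hence
$$\mathcal C(f)\ge c\,\mathcal D(f)-C\int_{x<3}w\langle r\rangle|f|^4.$$
On $1\le r\le3/B$ we have $r|\epsilon|^2\lesssim N^2$, and on $r\le1$ we use $H^1\subset L^4$. Since $p\gtrsim B$,
$$\int_{x<3}w\langle r\rangle|\epsilon|^2|f|^2\lesssim N^2B^{-1}\mathcal D(f)\le B^2\mathcal D(f).$$
This proves the claim for $\epsilon$.

For $v$, use $|v|^4\le2(Q^2+|\epsilon|^2)|v|^2$. It remains to bound $\int w\langle r\rangle Q^2|v|^2$. For a large fixed $R$, the part $r>R$ is absorbed by $\mathcal D(v)$. The part $r<R$ is $O(w_0)$.

*The case $K>1$.* For every $R$, uniformly on windows,
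$$\liminf_{B\to0}\frac{\mathcal D(v)}{w_0}\ge\int_{r<R}e^{2Kr}\langle r\rangle^{-2}Q^2.$$
The right side tends to infinity with $R$. So $\mathcal D(v)/w_0\to\infty$, and the term $Cw_0$ is absorbed. ∎

## 5. The local terms

The next lemma handles the linear terms in (11). It takes the place of the Spectral Property.

**Lemma 5.** *Let $K>K_0$ and $\delta>0$. There is $C_\delta$ such that, for $B<1/C_\delta$ and every $B$-window $[s_1,s_2]$,*
$$\int_{s_1}^{s_2}\|\epsilon\|_{\rm loc}^2\,ds\le\frac\delta{w_0}\int_{s_1}^{s_2}\mathcal D(\epsilon)\,ds+C_\delta\big(1+B^4(s_2-s_1)\big).$$

*Proof.* We claim that there is $n$ such that, for all $B<1/n$, all $\tau\in\mathbb R$ and all complex pairs $f=(f_1,f_2)\in H\times H$,
$$\|f\|_{\rm loc}^2\le\frac\delta{w_0}\mathcal D(f)+n\Big|\int f_2\rho\Big|^2+\frac n{\langle\tau\rangle^2}\big\|(L_+f_1-\tau f_2,\ L_-f_2-\tau f_1)\big\|_{\rm loc}^2.\tag{19}$$

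Otherwise, take counterexamples $B_n,\tau_n,f^n$ with $\|f^n\|_{\rm loc}=1$. By (18) and Rellich's theorem, a subsequence converges weakly in $H^1_{\rm loc}$, and strongly in $\|\cdot\|_{\rm loc}$, to some $f\ne0$. The limit satisfies $\int f_2\rho=0$ and
$$\int e^{2Kr}\langle r\rangle^{-2}(|\nabla f|^2+|f|^2)\le1/\delta.$$
Thus $e^{K_0r}f_i\in H$.

If $|\tau_n|\to\infty$ along a subsequence, the last term of (19) forces $f=0$ as a distribution. Otherwise we may assume $\tau_n\to\tau$, and then $f$ solves the system in Lemma 2. If $\tau\ne0$, that lemma gives $f=0$. If $\tau=0$, then $f_1=0$ and $f_2\in\mathbb CQ$, so $\int f_2\rho=0$ gives $f=0$. This proves (19).

By (4), (9) and (11),
$$\|\partial_s\epsilon_1-L_-\epsilon_2\|_{\rm loc}+\|\partial_s\epsilon_2+L_+\epsilon_1\|_{\rm loc}\lesssim B^2.$$
Apply (19) to
$$f=\int_{s_1}^{s_2}e^{-i\tau s}(\epsilon_1,-i\epsilon_2)\,ds.$$
Up to unimodular factors, the pair in the last term of (19) consists of the Fourier transforms of these two errors, plus boundary terms of norm $O(1)$. Integrate in $\tau$, using Plancherel's theorem, (8), and $\int\langle\tau\rangle^{-2}d\tau<\infty$. ∎

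## 6. The Lyapunov functional

For a weight, put $\alpha=x-Bg$ and
$$q(f)=\int|\nabla f|^2+\alpha\,j(f)+(\kappa-X)|f|^2,\qquad\mathcal F(f)=q(f)-\tfrac12\int|f|^4.$$
Since $|\alpha|\lesssim\langle x\rangle^{-1}$ and $|\kappa-X|\lesssim\langle x\rangle^{-2}$, we have $|q|\lesssim N_B^2$. For $f$ of finite variance,
$$\mathcal F(f)=E(f)+\kappa\|f\|^2+B\int rj(f)-(\mathcal Af,f).\tag{20}$$

**Lemma 6.** *On a $B$-window, with a number $\mathcal F_B$ independent of time,*
$$\mathcal F(v)-\mathcal F_B=2d_0(\kappa-1)B(b-B)+O(B^4+N^2).\tag{21}$$
*If $\kappa=1$ and $\eta$ is small enough, depending on $(k,\theta)$, then*
$$\mathcal F(v)-\mathcal F_B\ge cN^2-CB^4.\tag{22}$$

*Proof.* By (5) and (20), half the gradient of $\mathcal F$ at $Q_B$ is $(\kappa-1)Q_B-\frac14B^2r^2Q_B-\mathcal AQ_B$. Put $V(f)=\int Q^2(3f_1^2+f_2^2)$ for $f=f_1+if_2$. Using (17),
$$\mathcal F(v)=\mathcal F(Q_B)+2(\kappa-1)(\epsilon,Q_B)+q(\epsilon)-V(\epsilon)-\tfrac12\int|\epsilon|^4+O(B^2N+B^4).$$
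By (1), $\frac12\int|\epsilon|^4\le2\eta^2N^2$. So (7) gives (21), with $\mathcal F_B=\mathcal F(Q_B)+(\kappa-1)d_0B^2$.

Now let $\kappa=1$, and write
$$q(f)=\int|f'+\tfrac i2\alpha f|^2+(m^2r^{-2}+W)|f|^2,\qquad W=X(\infty)-X-\alpha^2/4.$$
For the first pair, $W$ equals $9-x^2(1+w^2)/4$ on $x\le3$, and $81/(2x^2)$ on $x\ge3$. For the second pair, it equals $\kappa_2-(x^2-G^2)/4$, which is nonnegative by (15). Since $W$ is concave in $(g,X)$, we get $W\gtrsim\langle x\rangle^{-2}$ for our weight. Hence $q\simeq N_B^2$.

Let $\Pi(f)$ be the sum of the squares of the three products in (3). We claim that, for small $B$,
$$q-V+C\,\Pi\ge c\,q.$$
If not, there are $B_n\to0$ and $f^n$ with $q(f^n)=1$, $\Pi(f^n)\to0$ and $\liminf V(f^n)\ge1$. Note that $\alpha\to0$ and $W\to1$ locally uniformly. So a weak local limit $f$ satisfies
$$\int|\nabla f|^2+|f|^2\le1\le V(f),\qquad \Pi(f)=0.$$
This contradicts Lemma 1. The claim and (8) give (22). ∎

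**Proposition 7.** *Let $[s_1,s_2]$ be a $B$-window, and write $[\mathcal F]=\mathcal F(v(s_2))-\mathcal F(v(s_1))$.*

1. *For every weight, $[\mathcal F]\le CBw_0(s_2-s_1)+CB^4$.*
2. *If $K>1$, then $[\mathcal F]\le-cB\int_{s_1}^{s_2}\mathcal D(v)\,ds+CB^4$.*
3. *If $K_0<K<1$, there is a constant $A$ such that $[\mathcal F]\le CB^4$ whenever $N\ge AB^2$ on $[s_1,s_2]$.*

*Proof.* The case $g=r$, $X=0$ of (12) is $\frac d{ds}\int rj(v)=2E(v)$. So (20) gives
$$[\mathcal F]=[E(v)]+2B\int_{s_1}^{s_2}E(v)\,ds-J,$$
where $J=[(\mathcal Av,v)]$. Applying (12) to $v$ and to $\epsilon$ gives two expressions for $J$:
$$J=B\int_{s_1}^{s_2}\mathcal C(v)\,ds=2[(\mathcal AQ_B,\epsilon)]+\int_{s_1}^{s_2}\big(B\,\mathcal C(\epsilon)-2(\mathcal A\epsilon,iS)\big)\,ds.$$
All terms in the two resulting formulas for $[\mathcal F]$ are continuous on $H$. The formulas therefore extend from regular solutions of finite variance to all solutions, by approximating $u$ while keeping the functions $\lambda,\gamma$ fixed.

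By (10) and (17), the terms containing $E(v)$ or $\mathcal AQ_B$ are $O(B^4)$. Parts 1 and 2 now follow from Proposition 4.

For part 3, use (16), $p\langle x\rangle^{-2}\ge\langle r\rangle^{-4}$ and Cauchy–Schwarz:
$$|(\mathcal A\epsilon,iS)|\lesssim B\,\mathcal D(\epsilon)^{1/2}\Big(\int w\langle r\rangle^6|S|^2\Big)^{1/2}.$$
Since $w\le w_0e^{2Kr}$ with $K<1$, (11) gives
$$\int w\langle r\rangle^6|S|^2\lesssim w_0\big(\|\epsilon\|_{\rm loc}^2+N^4+B^4\big).$$
By Proposition 4, the integrand in the second expression for $J$ is therefore at least
$$cB\,\mathcal D(\epsilon)-CBw_0\big(\|\epsilon\|_{\rm loc}^2+B^4\big).$$
Lemma 5 with small $\delta$, followed by (18), yields
$$J\ge Bw_0\int_{s_1}^{s_2}(cN^2-CB^4)\,ds-CB^4.$$
The integrand is nonnegative if $N\ge AB^2$ with $A$ large. ∎

## 7. Proof of the theorem

Fix two weights with $K_0<K<1$ and $\ell<2$, one with $\kappa=1$ and one with $\kappa<1$. Fix $\eta$ so that (22) holds for the first. Fix $A$ large enough for Proposition 7(3) to hold for both. Constants may now depend on these choices.

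For small $b_*>0$, let $\mathcal P$ be the set of $u\in\mathcal U$ with
$$0<b<b_*,\qquad N_b(v-Q_b)<2Ab^2,\qquad|E(v)|<b^4,\qquad\|u\|^2<\|Q\|^2+\eta^2/2.$$
This set is open. To see that it is nonempty, take
$$v=Q-\tfrac{iB}4(r^2-c_0)Q+a(Q+\Lambda Q),\qquad a\in\mathbb R.$$
This function satisfies the orthogonality conditions and has $b=B$. Since $E(v)=-2a\|Q\|^2+O(a^2+B^2)$, some $a=O(B^2)$ gives $E(v)=0$. Then $\|v-Q_B\|_H\le C_0B^2$, where $C_0$ depends only on $m$. We take $A\ge C_0$.

### One step

**Proposition 8.** *Suppose $u\in\mathcal P$ at time $s_0$, and let $B=b(s_0)$. Then there is a $B$-window $[s_0,s_1]$ such that $u\in\mathcal P$ at time $s_1$, and*
$$\tfrac12B^{5/2}\le B-b(s_1)\le B^{5/2},\qquad\log(s_1-s_0)=\frac{\pi+o(1)}B,\tag{23}$$
$$\int_{s_0}^{s_1}\!\!\int_{r>3/B}\big(|\nabla v|^2+r^{-2}|v|^2\big)\,ds\lesssim B^{5/2}.\tag{24}$$
*Here $o(1)\to0$ as $B\to0$, uniformly in the solution.*

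*Proof.* Conservation of mass gives
$$\|\epsilon\|^2=\|u\|^2-\|Q\|^2-2(\epsilon,Q_B)\le\eta^2/2+CN.\tag{25}$$
So the inequalities (6) are strict at $s_0$. Let $[s_0,s_*)$ be the maximal interval on which the solution exists, lies in $\mathcal U$ and satisfies them strictly.

*The remainder.* Given $s$ in this interval, let $s'$ be the last time in $[s_0,s]$ at which $N\le AB^2$. If there is none, let $s'=s_0$. Then $N(s')\le2AB^2$, and either $s'=s$ or $N\ge AB^2$ on $[s',s]$.

Apply Proposition 7(3) and Lemma 6 on $[s',s]$. The weight with $\kappa=1$ gives the first bound below. The weight with $\kappa<1$ then gives the second:
$$N(s)\lesssim B^2,\qquad b(s')\le b(s)+CB^3.\tag{26}$$

*The speed.* By (26), the error in (21) is $O(B^4)$ for every weight. Take any weight with $\kappa<1$, and call its exponent $\mu_-$. Proposition 7(1) gives
$$B-b(s)\le Ce^{-\mu_-/B}(s-s_0)+CB^3.\tag{27}$$
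Take any weight with $K>1$, and call its exponent $\mu_+$. Since $\kappa=9$, Propositions 7(2) and 4 give
$$B-b(s)+CB^3\ge c\int_{s_0}^s\mathcal D(v)\,ds\ge ce^{-\mu_+/B}(s-s_0).\tag{28}$$

*The exit.* By (28), $s_*<\infty$. By (9) and (F1), the solution continues past $s_*$ in $\mathcal U$, so $[s_0,s_*]$ is a window. By (10), (25), (26) and (28), the only possible equality in (6) at $s_*$ is $b(s_*)=B-B^{5/2}$.

Let $s_1$ be the time $s'$ associated with $s=s_*$. Then (26) gives the first part of (23). In particular $s_1>s_0$, so $N(s_1)\le AB^2$.

By (14), both $\mu_-$ and $\mu_+$ can be taken arbitrarily close to $\pi$. Hence (27) and (28) at $s=s_1$ give the second part of (23). Estimate (24) also follows from (28).

Finally, put $B'=b(s_1)$. At time $s_1$,
$$N_{B'}(v-Q_{B'})\le(B/B')AB^2+CB^{5/2}<2AB'^2,$$
$$|E(v)|\le e^{-B(s_1-s_0)}B^4<B'^4.$$
So $u\in\mathcal P$ at time $s_1$. ∎

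### The rate

Start from data in $\mathcal P$ at $s_0=0$, and iterate Proposition 8. We obtain times $s_n\to\infty$ and values $B_n=b(s_n)$ decreasing to $0$.

By (23), $B_{n+1}/B_n\to1$ and $n\lesssim B_n^{-3/2}$. Summing the lengths of the windows gives $B_n\log s\to\pi$, uniformly for $s\in[s_n,s_{n+1}]$. By (9),
$$-\frac{\lambda_s}\lambda\sim\frac\pi{\log s},\qquad\text{so}\qquad\log\lambda\sim-\frac{\pi s}{\log s}.$$
Hence $T=\int_0^\infty\lambda^2ds$ is finite. Since $\frac d{ds}(\lambda^2\log s)\sim-2\pi\lambda^2$,
$$T-t=\int_s^\infty\lambda^2\,ds\sim\frac{\lambda^2\log s}{2\pi}.$$
It follows that $\log|\log(T-t)|\sim\log s$, and therefore
$$\lambda(t)^2\sim\frac{2\pi(T-t)}{\log|\log(T-t)|}.$$
By (6), $\lambda\|\nabla u\|=\|\nabla v\|\to\|\nabla Q\|$. So the solution blows up at $T$ with the stated rate.

### The limit in $L^2$

Let $t_n=t(s_n)$ and $R_n=3\lambda(t_n)/B_n$. By (9) and (23), $\lambda$ is decreasing and $R_n$ decreases to $0$. Rescaling (24) and summing with (23) gives
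$$\int_{t_n}^T\!\int_{r>R_n}\big(|\nabla u|^2+r^{-2}|u|^2\big)\,dt\lesssim\sum_{l\ge n}B_l^{5/2}\le2B_n.\tag{29}$$
Let $\chi$ be a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\chi_n=\chi(r/R_n)$ and $\tilde u=u-\lambda^{-1}e^{i\gamma}Q(\cdot/\lambda)$.

*Away from the origin.* Fix $n$. The radial bound
$$\|u\|_{L^\infty(r>R_n)}^2\le2R_n^{-1}\|u\|\,\|u'\|_{L^2(r>R_n)}$$
gives
$$\big\|(i\partial_t+\Delta)\big((1-\chi_n)u\big)\big\|\le C_n\big(1+\|u'\|_{L^2(r>R_n)}\big).$$
By (29), the right side is integrable on $[t_n,T)$. Duhamel's formula shows that $(1-\chi_n)u$ converges in $L^2$ as $t\to T$. Hence so does $(1-\chi_n)\tilde u$.

*Near the origin.* We have $\frac d{dt}\|\chi_nu\|^2=2\int(\chi_n^2)'j(u)$. By (29), $\|\chi_nu\|^2$ varies by $O(B_n)$ on $[t_n,T)$. Also $\|\chi_nu(t_n)\|\to\|Q\|$, because $\int_{x<6}|\epsilon|^2\lesssim N^2$.

Finally, $v\rightharpoonup Q$ in $L^2$ as $t\to T$. So for fixed $n$,
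$$\|\chi_n\tilde u\|^2=\|\chi_nu\|^2-\|Q\|^2+o(1).$$
Together, these facts give
$$\lim_{n\to\infty}\ \limsup_{t\to T}\|\chi_n\tilde u(t)\|=0.$$

Thus $\tilde u(t)$ is Cauchy in $L^2$ as $t\to T$, and its limit is $u^*$. This completes the proof. ∎

## References

[Bu] N. Burq, Décroissance de l'énergie locale de l'équation des ondes pour le problème extérieur et absence de résonance au voisinage du réel, *Acta Math.* 180 (1998).

[BZ] N. Burq, M. Zworski, Geometric control in the presence of a black box, *J. Amer. Math. Soc.* 17 (2004).

[C] T. Cazenave, *Semilinear Schrödinger Equations*, Courant Lecture Notes 10, 2003.

[CGNT] S.-M. Chang, S. Gustafson, K. Nakanishi, T.-P. Tsai, Spectra of linearized operators for NLS solitary waves, *SIAM J. Math. Anal.* 39 (2007).

[D] K. Datchev, Quantitative limiting absorption principle in the semiclassical limit, *Geom. Funct. Anal.* 24 (2014).

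[FG] G. Fibich, N. Gavish, Theory of singular vortex solutions of the nonlinear Schrödinger equation, *Physica D* 237 (2008).

[FMR] G. Fibich, F. Merle, P. Raphaël, Proof of a spectral property related to the singularity formation for the $L^2$ critical nonlinear Schrödinger equation, *Physica D* 220 (2006).

[H] P. Hartman, *Ordinary Differential Equations*, Wiley, 1964.

[Ki] T. Kim, Absence of non-threshold embedded eigenvalues for nonlinear Schrödinger equations, arXiv:2610.26111.

[KK] B. Kwak, S. Kwon, A universal bound on the blow-up rate for the focusing mass-critical nonlinear Schrödinger equation, arXiv:2602.21968.

[Kw] M. K. Kwong, Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\mathbb R^n$, *Arch. Rational Mech. Anal.* 105 (1989).

[Mi] T. Mizumachi, Vortex solitons for 2D focusing nonlinear Schrödinger equation, *Differential Integral Equations* 18 (2005).

[MMSZ] Z. Ma, C. Miao, Y. Song, J. Zheng, Rough log-log blowup solutions to mass-critical NLS in higher dimensions $d\ge3$, arXiv:2609.29818.

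[MR] F. Merle, P. Raphaël, series of papers in *Geom. Funct. Anal.* 13 (2003); *Invent. Math.* 156 (2004); *Ann. of Math.* 161 (2005); *Comm. Math. Phys.* 253 (2005); *J. Amer. Math. Soc.* 19 (2006).

[OT] T. Ogawa, Y. Tsutsumi, Blow-up of $H^1$ solution for the nonlinear Schrödinger equation, *J. Differential Equations* 92 (1991).

[P] G. Perelman, On the formation of singularities in solutions of the critical nonlinear Schrödinger equation, *Ann. Henri Poincaré* 2 (2001).

[RS] P. Raphaël, J. Szeftel, Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS, *J. Amer. Math. Soc.* 24 (2011).

[SW] N. Shioji, K. Watanabe, Uniqueness and nondegeneracy of positive radial solutions of $\operatorname{div}(\rho\nabla u)+\rho(-gu+hu^p)=0$, *Calc. Var. PDE* 55 (2016).

[SZ] G. Simpson, I. Zwiers, Vortex collapse for the $L^2$-critical nonlinear Schrödinger equation, arXiv:1010.5864.

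[W] M. I. Weinstein, Nonlinear Schrödinger equations and sharp interpolation estimates, *Comm. Math. Phys.* 87 (1983); Modulational stability of ground states of nonlinear Schrödinger equations, *SIAM J. Math. Anal.* 16 (1985).
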